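\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mL}{\mathcal{L}}
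\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mX}{\mathcal{X}}

\title{GIT-stable divisors and the existence of cscK metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a polarized manifold $(X,L)$ admits a K\"ahler metric of constant scalar curvature if and only if $\Aut(X,L)$ is reductive and, for all effective $\bQ$-divisors $D$ of small degree, the K-(semi/poly)stability of $(X,D;L)$ is equivalent to the GIT-(semi/poly)stability of $D$. When there is no such metric, we find a single divisor $D$ in a fixed linear system $|lL|$, GIT-polystable if the group is reductive, such that $(X,\epsilon D;L)$ is K-unstable for every rational $\epsilon>0$. This gives an existence criterion which uses only ordinary test configurations and requires no uniformity. We also determine the smooth ample divisors on a cscK manifold along which there are cscK cone metrics of angle close to $2\pi$.
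\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

K-stability was modeled on geometric invariant theory, with the aim of detecting K\"ahler metrics of constant scalar curvature (cscK metrics). For Fano varieties, the two theories agree exactly on small boundaries. Zhou \cite{Zhou21} proved that on a K-polystable Fano variety $X$, a divisor $D\in|-lK_X|$ is GIT-(semi/poly)stable under $\Aut(X)$ precisely when $(X,\epsilon D)$ is K-(semi/poly)stable for small $\epsilon>0$, provided that $(X,\frac1lB)$ is log canonical for some $B\in|-lK_X|$. This was conjectured in \cite{GMGS21}, was known for projective space by \cite{ADL24}, and has been extended to linear systems in \cite{AH26}. These works rely on the theory of K-stability and K-moduli for Fano varieties, which has no counterpart for a general polarization.

For a general polarization, even the right stability condition is a delicate matter. Liu constructed a K-polystable polarized fivefold with no cscK metric (see \cite[Section 3]{TZ26}). Valid existence criteria have been obtained by allowing all non-Archimedean potentials of finite energy in place of test configurations \cite{BJ25}, or by requiring a uniform lower bound on the Futaki invariant \cite{Tru26}. In this paper we show that the comparison between GIT-stability and K-stability extends to every cscK manifold, and that it characterizes cscK manifolds.

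We need some notation for the statement. Let $X$ be a smooth projective variety of dimension $n$ with an ample line bundle $L$. Let $G$ be the identity component of the group of automorphisms of $X$ preserving $L$, and let $T\subset G$ be a maximal torus. Put $\deg D:=L^{n-1}\cdot D$. If $G$ is reductive, every effective divisor has a canonical $\bQ$-linearization, and GIT-stability refers to the action of $G$ with this linearization (Definition \ref{def:git}). Finally, we call $D\in|lL|$ \emph{centered} if it is cut out by a $T$-eigenvector whose weight is $l$ times the barycenter of the Duistermaat--Heckman measure. If $T$ is trivial, every member of $|lL|$ is centered.

\begin{theorem}\label{main}
Let $(X,L)$ be a polarized manifold. There is a positive integer $l$, depending only on $(X,L)$, such that the following statements are equivalent:
\begin{enumerate}
\item $c_1(L)$ contains a cscK metric,
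\item $G$ is reductive, and there is $c>0$ such that an effective $\bQ$-divisor $D$ with $\deg D<c$ is GIT-(semi/poly)stable if and only if $(X,D;L)$ is K-(semi/poly)stable,
\item $G$ is reductive, and for each GIT-polystable $D\in|lL|$ the pair $(X,\epsilon D;L)$ is K-semistable for some rational $\epsilon>0$,
\item for each centered $D\in|lL|$ the pair $(X,\epsilon D;L)$ is K-semistable for some rational $\epsilon>0$.
\end{enumerate}
\end{theorem}

In (2), the divisor may have any class and any singularities, and $c$ does not depend on it. In (3) and (4), the number $\epsilon$ may depend on $D$. Thus the existence of a cscK metric is decided by the nonnegativity of classical log Futaki invariants, for the pairs in one finite-dimensional family. The theorem also shows that K-polystability is not the right hypothesis for extending \cite{Zhou21} beyond the Fano case: statement (4) fails on Liu's fivefold.

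The implication from (1) to (2) holds for singular pairs as well. We call a polarized klt pair \emph{coercive} if it is K-polystable, its automorphism group is reductive, and its K-energy is coercive modulo this group (Definition \ref{def:coercive}). Both cscK manifolds and K-polystable log Fano pairs are coercive.

\begin{theorem}\label{main2}
Let $(X,\Delta;L)$ be a coercive pair. There is $c>0$ with the following property. An effective $\bQ$-Cartier $\bQ$-divisor $D$ with $\deg D<c$ is GIT-(semi/poly)stable under $\Aut^0(X,\Delta;L)$ if and only if $(X,\Delta+D;L)$ is K-(semi/poly)stable. In the polystable case, $(X,\Delta+D;L)$ is again coercive.
\end{theorem}

For $\Delta=0$ and $L$ a multiple of $-K_X$, this recovers the equivalence in \cite[Theorem 1.1]{Zhou21}, with no log canonicity assumption and with a threshold independent of $l$. That theorem also identifies two moduli stacks. We make no such claim here, since we do not study degenerations of the ambient variety in families. On the metric side, we obtain the log Yau--Tian--Donaldson conjecture of \cite[Conjecture 1.1]{AHZ21} near a cscK metric, together with a finite-dimensional criterion.

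\begin{corollary}\label{cone}
Suppose that $c_1(L)$ contains a cscK metric, and let $c$ be the constant of Theorem \ref{main2}. Let $D\subset X$ be a smooth ample divisor and let $\beta\in(0,1)$ be a rational number with $(1-\beta)\deg D<c$. Then the following statements are equivalent:
\begin{enumerate}
\item $c_1(L)$ contains a cscK cone metric of angle $2\pi\beta$ along $D$,
\item $(X,(1-\beta)D;L)$ is K-polystable,
\item $D$ is GIT-polystable.
\end{enumerate}
\end{corollary}

When $G$ is trivial, Theorem \ref{main2} and Corollary \ref{cone} are openness statements of a known kind, see \cite{Fuj19,Zhe22}. The issue is the presence of automorphisms which move $D$. Finite-dimensional stability conditions appear in other perturbation problems for cscK metrics, e.g.\ \cite{AP09,ST22}. Our argument is global and does not use the implicit function theorem. We move a K\"ahler form by an automorphism $g$ so as to nearly minimize its $J$-energy. The contribution of $D$ to the K-energy then splits into the Kempf--Ness function of $D$ at $g$ and an error, which the K-energy of $X$ controls uniformly over all translates of $D$ (Proposition \ref{key}).

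The closest precedent for the converse is \cite[Theorem 3.1]{ZZ21}. It characterizes the uniform K-stability of a log Fano pair by adding all anticanonical $\bR$-divisors with one fixed coefficient. Our converse takes two recent theorems as input, due to Boucksom--Jonsson \cite{BJ25} and to Trusiani \cite{Tru26}; they are recalled as Theorems \ref{BJ} and \ref{Tr}. The new step is to show that a potential violating stability is strictly destabilizing for a centered divisor of bounded degree. It rests on an approximation of centered divisors which keeps the weight exactly at the barycenter (Proposition \ref{approx}). The use of multiplier ideals to bound the degree follows \cite{BlJ20}.

\section{Preliminaries}\label{sec:2}

The ground field is $\bC$. A \emph{polarized pair} $(X,\Delta;L)$ consists of a normal projective variety $X$ of dimension $n$, an effective $\bQ$-divisor $\Delta$ with $K_X+\Delta$ $\bQ$-Cartier, and an ample line bundle $L$. We write $V:=L^n$ and $G:=\Aut^0(X,\Delta;L)$, a connected linear algebraic subgroup of $\Aut(X)$. The letter $D$ always denotes an effective $\bQ$-Cartier $\bQ$-divisor, and $G_D$ is the identity component of its stabilizer in $G$. A connected group which preserves a divisor preserves each component, so $G_D=\Aut^0(X,\Delta+D;L)$.

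\subsection{K-stability of polarized pairs}

We follow \cite{BHJ17}. Test configurations $(\mX,\mL)$ of $(X,L)$ are normal and ample, and come with an identification of the fiber over $1$ with $(X,L)$. A one-parameter subgroup $\lambda$ of $G$ gives the test configuration $\mX_\lambda=X\times\bA^1$ with the action $\tau\cdot(x,t)=(\lambda(\tau)x,\tau t)$. We have $\mX_\lambda\cong\mX_{\lambda'}$ if and only if $\lambda(\tau)\lambda'(\tau)^{-1}$ has a limit in $G$ as $\tau\to0$.

\begin{definition}
Let $(\bar\mX,\bar\mL)\to\bP^1$ be the compactification of a test configuration, and let $\bar\Delta$ be the closure of $\Delta\times\bC^*$. Put
$$\Fut_\Delta(\mX,\mL):=\frac{(K_{\bar\mX/\bP^1}+\bar\Delta)\cdot\bar\mL^n}{V}-\frac{n\,(K_X+\Delta)\cdot L^{n-1}}{(n+1)V^2}\,\bar\mL^{n+1}.$$
The pair is \emph{K-semistable} if this number is always nonnegative. It is \emph{K-polystable} (resp.\ \emph{K-stable}) if moreover it vanishes only when $\mX\cong\mX_\lambda$ for a one-parameter subgroup $\lambda$ of $G$ (resp.\ for the trivial one).
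\end{definition}

Note that $\Fut_{\Delta+D}$ is an affine function of $D$. The non-Archimedean K-energy satisfies $M^{\NA}_\Delta\leq\Fut_\Delta$, with equality when the central fiber is reduced. K-semistability is equivalent to $M^{\NA}_\Delta\geq0$ on all test configurations \cite[Sections 7 and 8]{BHJ17}.

\subsection{Energy functionals}

Assume that $(X,\Delta)$ is klt. Integrals and integrations by parts are understood on a fixed log resolution. We normalize $dd^c$ by $dd^c\log|s|_h^2=[\Div(s)]-c_1(h)$. Let $\omega\in c_1(L)$ be the rescaled Fubini--Study form of an embedding by a complete linear system $|m_0L|$, and let $\mH$ be the space of K\"ahler forms $\omega_u=\omega+dd^cu$ with $u$ smooth. Set
$$\MA(u):=V^{-1}\omega_u^n,\qquad E(u):=\frac1{(n+1)V}\sum_{j=0}^n\int u\,\omega^j\wedge\omega_u^{n-j},\qquad J(\omega_u):=\sup u-E(u).$$
Then $J\geq 0$, and $J$ differs from Aubin's functional by a bounded amount. For a closed $(1,1)$-current $\chi$ set
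$$F_\chi(\omega_u):=\frac1V\sum_{j=0}^{n-1}\int u\,\chi\wedge\omega^j\wedge\omega_u^{n-1-j}-\frac{n\,(\chi\cdot L^{n-1})}{V}E(u).$$
We write $F_D$ when $\chi=[D]$. We will use the following standard identities:
\begin{equation}\label{eq:basic}
F_\omega(\omega_u)=E(u)-\int u\,\MA(u),\qquad F_{dd^c\psi}(\omega_u)=\int\psi\,\MA(u)-\int\psi\,\MA(0).
\end{equation}
The functionals $E$ and $F_\chi$ are cocycles under a change of reference form. Taking $g^*\omega$ as an intermediate reference form, we get for $g\in G$ and $\omega'\in\mH$
\begin{equation}\label{eq:cocycle}
F_D(g^*\omega')=F_D(g^*\omega)+F_{gD}(\omega'),\qquad J(g^*\omega')\leq J(g^*\omega)+J(\omega').
\end{equation}
If $\theta$ is a smooth closed form with $-C\omega\leq\theta\leq C\omega$, then normalizing $\sup u=0$ in the definition gives
\begin{equation}\label{eq:smooth}
|F_\theta|\leq(2n+1)C\,J.
\end{equation}

A smooth Hermitian metric on $K_X+\Delta$, with curvature form $\eta$, determines a probability measure $\mu_0$ on $X$. As the pair is klt, $\mu_0$ has an $L^p$ density on the resolution for some $p>1$ \cite[Section 3]{BBEGZ19}. The \emph{K-energy} is
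$$\mM:=\Ent+F_\eta,\qquad\Ent(\omega_u):=\int\log\frac{\MA(u)}{\mu_0}\,\MA(u)\geq0.$$
If $(X,\Delta+D)$ is klt, then by \eqref{eq:basic} its K-energy is $\mM+F_D$ up to an additive constant. A Fubini--Study metric on a test configuration gives a ray $\omega_t\in\mH$, where $t=-\log|\tau|^2$. By \cite[Theorem 4.2]{BHJ19},
\begin{equation}\label{eq:slope}
\lim_{t\to\infty}t^{-1}(\mM+F_D)(\omega_t)=M^{\NA}_{\Delta+D}(\mX,\mL).
\end{equation}
In particular, a klt pair whose K-energy is bounded below is K-semistable.

\begin{definition}\label{def:coercive}
Put $J_G(\omega'):=\inf_{g\in G}J(g^*\omega')$. A polarized klt pair is \emph{coercive} if it is K-polystable, $G$ is reductive, $\mM$ is $G$-invariant, and $\mM\geq\delta J_G-C$ on $\mH$ for some $\delta,C>0$.
\end{definition}

\begin{example}\label{ex:coercive}
A polarized manifold with a cscK metric is coercive by \cite{BDL20} and the Matsushima--Lichnerowicz theorem. The infimum in \cite{BDL20} is taken over $\Aut^0(X)$. This makes no difference, because $\Aut^0(X)$ is the product of $G$ and a group of isometries of the cscK metric. A K-polystable log Fano pair, polarized by a multiple of $-K_X-\Delta$, admits a K\"ahler--Einstein metric by \cite{LXZ22}. It is therefore coercive by \cite{BBEGZ19,Dar17}.
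\end{example}

\subsection{GIT-stability of divisors}

We continue to assume that $(X,\Delta)$ is klt. For $g\in G$ put $\kappa_D(g):=F_D(g^*\omega)$. The next lemma is a form of the familiar relation between energy functionals and norms on CM or Chow line bundles.

\begin{lemma}\label{KN}
Let $H\subset G$ be a connected reductive subgroup. For sufficiently divisible $m$ there is an $H$-linearization of $\mO_X(mD)$ such that the section $s$ defining $mD$ satisfies
\begin{equation}\label{eq:KN}
m\,\kappa_D(g)=\log\|g\cdot s\|^2+O(1),\qquad g\in H,
\end{equation}
and $\kappa_D(g)=0$ whenever $g\cdot s=s$. Here $\|\cdot\|$ is any norm on $H^0(X,mD)$. If $\lambda$ is a one-parameter subgroup of $H$ and $w$ is the least weight of $\lambda$ occurring in $s$, then
\begin{equation}\label{eq:weight}
\Fut_{\Delta+D}(\mX_\lambda)=\Fut_\Delta(\mX_\lambda)-w/m.
\end{equation}
\end{lemma}

\begin{proof}
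Start with any $m$ for which $\mO_X(mD)$ is an $H$-linearized line bundle. Choose a smooth metric $h$ on it, with curvature $\theta$. For a nonzero section $\sigma$ put $N(\sigma):=\int\log|\sigma|_h^2\,\MA(0)$. By the compactness of sup-normalized quasi-psh functions, $N(\sigma)=\log\|\sigma\|^2+O(1)$. From \eqref{eq:basic} and a change of variables,
$$\kappa_{\Div(\sigma)}(g)=N(g\cdot\sigma)-N(\sigma)+a(g),\qquad a(g):=F_\theta(g^*\omega)+\frac1V\int\log\frac{h}{g^*h}\,(g^*\omega)^n.$$
The function $a$ is continuous and independent of $\sigma$. By \eqref{eq:cocycle} we have $\kappa_D(g_1g_2)=\kappa_D(g_2)+\kappa_{g_2D}(g_1)$, so $a\colon H\to\bR$ is a homomorphism. Hence $a=\sum a_i\log|\chi_i|^2$, where the $\chi_i$ form a basis of the character group and $a_i\in\bR$.

Apply \eqref{eq:slope} to $\mX_\lambda$ with the boundaries $\Delta$ and $\Delta+\epsilon D$ for a small $\epsilon>0$. It shows that the slope of $\kappa_D(\lambda(\tau))$ is the rational number $\Fut_{\Delta+D}(\mX_\lambda)-\Fut_\Delta(\mX_\lambda)$. The slope of $N(\lambda(\tau)\cdot s)$ is the integer $-w$. As $\lambda$ is arbitrary, the $a_i$ are rational. After replacing $m$ by a multiple and twisting the linearization by a character, we have $a=0$. All the assertions follow.
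\end{proof}

\begin{definition}\label{def:git}
Suppose that $G$ is reductive, and take $s$ as in Lemma \ref{KN} with $H=G$. We say that $D$ is \emph{GIT-semistable} if $0\notin\overline{G\cdot s}$, \emph{GIT-polystable} if $G\cdot s$ is closed, and \emph{GIT-stable} if in addition the stabilizer of $s$ is finite.
\end{definition}

These notions do not depend on $m$ and do not change when $D$ is rescaled. By \eqref{eq:weight}, if the Futaki character of $(X,\Delta;L)$ vanishes, then the Hilbert--Mumford weights are the log Futaki invariants. So we are using the CM linearization, as in \cite{Zhou21}.

\begin{example}\label{ex:centered}
Let $T\subset G$ be a maximal torus, and linearize $L$ for $T$. The barycenter $b$ of the Duistermaat--Heckman measure is a rational point of the moment polytope. If $s\in H^0(X,mL)$ is an eigenvector of weight $\alpha$, we call $\alpha-mb$ its \emph{normalized weight}. A \emph{centered divisor} is a positive rational multiple of $\Div(s)$, where $s$ has normalized weight zero.

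If $\mO_X(mD)=L^m$ and $\theta=m\omega$ in the proof above, then \eqref{eq:basic} gives $a(g)=mE(u_g)$, where $g^*h=he^{-mu_g}$. The slopes of $E(u_g)$ along $T$ are given by the barycenter. Hence the $T$-weights for the linearization of Lemma \ref{KN} are the normalized weights.

If $G$ is reductive, then centered divisors are GIT-polystable. Indeed, take a Hermitian norm invariant under a maximal compact subgroup containing the compact torus of $T$. Distinct weight spaces are orthogonal, so a vector $s$ of weight zero is orthogonal to $\mathrm{Lie}(G)\cdot s$. Its orbit is then closed by \cite{KN79}.
\end{example}

\subsection{Non-Archimedean potentials}\label{subsec:na}

Here $X$ is smooth and $\Delta=0$. We collect what we need from \cite{BHJ17,BJ22,BJ23}. Test configurations correspond to the functions
\begin{equation}\label{eq:FS}
\psi(v)=\frac1m\max_i\{\lambda_i-v(s_i)\}
\end{equation}
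on the Berkovich space of semivaluations $v$ of $X$. Here $\lambda_i\in\bQ$, and the $s_i\in H^0(X,mL)$ are finitely many nonzero sections with no common zero. Let $\mE^1$ be the space of decreasing limits of such functions with finite energy $E^{\NA}$. Each $\varphi\in\mE^1$ has a Monge--Amp\`ere probability measure $\mu_\varphi$, against which it is integrable. Put
$$J^{\NA}(\varphi):=\sup\varphi-E^{\NA}(\varphi),\qquad Q(\varphi):=E^{\NA}(\varphi)-\int\varphi\,d\mu_\varphi,\qquad\Ent^{\NA}(\varphi):=\int A_X\,d\mu_\varphi,$$
where $A_X$ is the log discrepancy. The functional $Q$ is usually denoted by $I^{\NA}-J^{\NA}$. The K-energy has the form $M^{\NA}=\Ent^{\NA}+R$, and there is a constant $C_X$ such that
\begin{equation}\label{eq:nabounds}
0\leq Q\leq nJ^{\NA},\qquad|R|\leq C_XJ^{\NA}.
\end{equation}
The second bound is the non-Archimedean form of \eqref{eq:smooth}. In the strong topology of $\mE^1$, the functionals $J^{\NA},Q,R$ are continuous, and $\mu_\varphi$ varies weakly continuously.

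For an effective $D\sim_\bQ L$ we define
\begin{equation}\label{eq:FNA}
F_D^{\NA}(\varphi):=Q(\varphi)-\int v(D)\,d\mu_\varphi(v)=E^{\NA}(\varphi)-\int\big(\varphi(v)+v(D)\big)\,d\mu_\varphi(v).
\end{equation}
This is finite if $\varphi$ has finite entropy, since $v(D)\leq A_X(v)/\mathrm{lct}(X;D)$. Passing from $X$ to $(X,\epsilon D)$ replaces $A_X(v)$ by $A_X(v)-\epsilon v(D)$ and $K_X$ by $K_X+\epsilon L$. Thus the formulas of \cite[Section 7]{BHJ17} give, on test configurations,
\begin{equation}\label{eq:logM}
M^{\NA}_{\epsilon D}=M^{\NA}+\epsilon F_D^{\NA}.
\end{equation}

We also use the twisting action, see \cite[Section 2]{Li22} and \cite{BJ25}. Let $N_\bR$ be the real span of the one-parameter subgroups of $T$. Every $T$-invariant $\varphi\in\mE^1$ is a decreasing limit of functions \eqref{eq:FS} in which the $s_i$ are eigenvectors, say of normalized weights $\alpha_i$. For $\xi\in N_\bR$, the twist $\psi_\xi$ is obtained by replacing $\lambda_i$ with $\lambda_i+\langle\alpha_i,\xi\rangle$. This extends to an order-preserving action on $T$-invariant potentials. With our normalization of the weights,
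$$E^{\NA}(\varphi_\xi)=E^{\NA}(\varphi),\qquad M^{\NA}(\varphi_\xi)=M^{\NA}(\varphi)+\Fut(\xi),$$
where $\Fut$ is the Futaki character. The reduced norm $J_T^{\NA}(\varphi):=\inf_\xi J^{\NA}(\varphi_\xi)$ vanishes exactly on the twists of constants, that is, on real product configurations.

The following is one direction of the $T$-equivariant version of \cite[Theorem A]{BJ25}.

\begin{theorem}[Boucksom--Jonsson]\label{BJ}
Suppose that the Futaki character vanishes on $T$ and that $c_1(L)$ contains no cscK metric. Then there is a $T$-invariant $\varphi\in\mE^1$ with $M^{\NA}(\varphi)\leq0$ and $J_T^{\NA}(\varphi)>0$.
\end{theorem}

We also need the solution of the entropy regularization conjecture \cite[Corollary A]{Tru26}.

\begin{theorem}[Trusiani]\label{Tr}
Every $\varphi\in\mE^1$ is a strong limit of potentials $\varphi_j$ of test configurations such that $\Ent^{\NA}(\varphi_j)\to\Ent^{\NA}(\varphi)$.
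\end{theorem}

\section{Small boundaries on a coercive pair}\label{sec:3}

Throughout this section $(X,\Delta;L)$ is a coercive pair. We begin with an estimate which depends on a divisor only through its degree.

\begin{lemma}\label{uniform}
There are $a,C_1>0$ such that every $D$ satisfies
$$F_D\geq-C_1\deg D\cdot(1+J+\Ent)\quad\text{on }\mH,$$
and such that $(X,\Delta+D)$ is klt if $\deg D\leq a$.
\end{lemma}

\begin{proof}
The case $D=0$ is trivial, so by rescaling we may assume that $\deg D=1$. In this proof $C$ denotes constants independent of $D$. The degree is positive on nonzero pseudoeffective classes. Hence the class of $D$ lies in a fixed bounded subset of $N^1(X)_\bR$. Fix smooth forms representing a basis of $N^1(X)_\bR$. On the resolution we can then write
$$[D]=\theta+dd^c\psi,\qquad-C\omega\leq\theta\leq C\omega,\qquad\sup\psi=0,$$
where $\theta$ is a linear combination of these forms. In particular $\psi$ is $C\omega$-psh. By the uniform Skoda integrability theorem, H\"older's inequality and the $L^p$ bound on $\mu_0$, there is a rational $a>0$, independent of $D$, with
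$$\int e^{-a\psi}\,d\mu_0\leq C.$$
This integrability says that $(X,\Delta+aD)$ is klt. By Jensen's inequality it also gives
$$-a\int\psi\,\MA(u)\leq\Ent(\omega_u)+\log C.$$
Since $\psi\leq0$, \eqref{eq:basic} yields $F_D(\omega_u)\geq F_\theta(\omega_u)+\int\psi\,\MA(u)$. We conclude by \eqref{eq:smooth}.
\end{proof}

The K-energy is bounded below, so we may set $\mM^+:=\mM-\inf\mM+1\geq1$.

\begin{proposition}\label{key}
There are $c,C_2>0$ with the following property. Every $\omega'\in\mH$ can be written as $\omega'=g^*\omega''$, with $g\in G$ and $J(\omega'')\leq C_2\mM^+(\omega')$, in such a way that
\begin{equation}\label{eq:key}
(\mM^++F_D)(\omega')\geq\tfrac12\mM^+(\omega')+\kappa_D(g)
\end{equation}
for all $D$ with $\deg D<2c$. For these $D$, the pair $(X,\Delta+D)$ is klt.
\end{proposition}

\begin{proof}
Write $\omega'=g^*\omega''$ with $J(\omega'')\leq J_G(\omega')+1$. Coercivity bounds $J(\omega'')$ by a fixed multiple of $\mM^+(\omega')$. Since $\mM$ is $G$-invariant, we have $\Ent(\omega'')=\mM(\omega')-F_\eta(\omega'')$. Together with \eqref{eq:smooth}, this gives
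$$1+J(\omega'')+\Ent(\omega'')\leq C_2\mM^+(\omega')$$
for a constant $C_2$ independent of $\omega'$. Now use \eqref{eq:cocycle}, and apply Lemma \ref{uniform} to the divisor $gD$, which has the same degree as $D$. We obtain
$$F_D(\omega')=\kappa_D(g)+F_{gD}(\omega'')\geq\kappa_D(g)-C_1C_2\deg D\cdot\mM^+(\omega').$$
It suffices to take $c=\min\{a/2,\,1/(4C_1C_2)\}$.
\end{proof}

\begin{lemma}\label{orbit}
Suppose that $D$ is GIT-polystable. Then $G_D$ is reductive, $\kappa_D$ vanishes on $G_D$, and there is $C_D>0$ such that
$$\inf_{h\in G_D}J((gh)^*\omega)\leq C_D\,(\kappa_D(g)-\inf\kappa_D+1)\quad\text{for all }g\in G.$$
\end{lemma}

\begin{proof}
Let $s$ be as in Lemma \ref{KN}. The connected group $G_D$ acts on $s$ by a character, which is trivial because $0\notin\overline{G\cdot s}$. So $G_D$ is the identity component of the stabilizer of $s$, and $\kappa_D$ vanishes on it. It is reductive by Matsushima's criterion, as $G\cdot s$ is affine.

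Embed $G$ in $\mathrm{PGL}(H^0(X,m_0L)^*)$, and put $|g|:=\|\tilde g\|\,\|\tilde g^{-1}\|$ for any lift $\tilde g$ of $g$. The oscillation of a potential of $g^*\omega$ is at most $\frac2{m_0}\log|g|$, and hence so is $J(g^*\omega)$. Consider, for large $r$,
$$\rho(r):=\sup_{\|g\cdot s\|\leq r}\ \inf_{h\in G_D}|gh|.$$
The orbit is closed, so the map $G/G_D\to H^0(X,mD)$ is finite, and in particular proper. Therefore $\rho(r)<\infty$. The function $\rho$ is semialgebraic, so it has at most polynomial growth. The inequality now follows from \eqref{eq:KN}.
\end{proof}

\begin{theorem}{\rm (= Theorem \ref{main2})}\label{thm:small}
Let $c$ be as in Proposition \ref{key}, and suppose that $\deg D<c$. Then $D$ is GIT-(semi/poly)stable if and only if $(X,\Delta+D;L)$ is K-(semi/poly)stable. In the polystable case, $(X,\Delta+D;L)$ is coercive.
\end{theorem}

\begin{proof}
Let $s$ be as in Lemma \ref{KN}. Since $\mM$ is $G$-invariant, $\Fut_\Delta(\mX_\lambda)=0$ for every one-parameter subgroup $\lambda$ of $G$. By \eqref{eq:weight}, $\Fut_{\Delta+D}(\mX_\lambda)$ is negative exactly when $\lambda(\tau)\cdot s\to0$ as $\tau\to0$. It is zero exactly when $\lambda(\tau)\cdot s$ has a nonzero limit.

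\emph{Semistability.} If the pair is K-semistable, then $D$ is GIT-semistable by the Hilbert--Mumford criterion. Conversely, if $D$ is GIT-semistable, then $\kappa_D$ is bounded below by \eqref{eq:KN}. Hence $\mM+F_D$ is bounded below by \eqref{eq:key}, and the pair is K-semistable by \eqref{eq:slope}. This argument only needs $\deg D<2c$, so it applies to $2D$ as well.

\emph{Polystability.} Suppose that the pair is K-polystable. Then $s$ is semistable, and by \cite{Kem78} there is $\lambda$ such that $s_0:=\lim_{\tau\to0}\lambda(\tau)\cdot s$ is nonzero and has a closed orbit. Thus $\Fut_{\Delta+D}(\mX_\lambda)=0$, and so $\mX_\lambda\cong\mX_{\lambda'}$ for a one-parameter subgroup $\lambda'$ of $G_D$. Let $g_0\in G$ be the limit of $\lambda(\tau)\lambda'(\tau)^{-1}$. As $\lambda'$ preserves $D$, we have $\Div(s_0)=g_0\Div(s)$. So $g_0\cdot s$ is a nonzero multiple of $s_0$, and the orbit of $s$ is closed.

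Conversely, suppose that $D$ is GIT-polystable, and let $(\mX,\mL)$ be a test configuration with $\Fut_{\Delta+D}(\mX,\mL)=0$. In the identity
$$\Fut_{\Delta+D}=\tfrac12\Fut_\Delta+\tfrac12\Fut_{\Delta+2D},$$
both terms on the right are nonnegative. Hence $\Fut_\Delta(\mX,\mL)=0$, and $\mX\cong\mX_\lambda$ for a one-parameter subgroup $\lambda$ of $G$. The limit $s_0=\lim_{\tau\to0}\lambda(\tau)\cdot s$ then exists, and it lies in the closed orbit $G\cdot s$. By \cite[Theorem 3.3]{BMRT13}, a limit which lies in the orbit has the form $s_0=u\cdot s$, where $u\in G$ satisfies $\lambda(\tau)u\lambda(\tau)^{-1}\to1$. The subgroup $\lambda':=u^{-1}\lambda u$ fixes $s$, so it lies in $G_D$. Moreover $\lambda(\tau)\lambda'(\tau)^{-1}\to u$, so $\mX\cong\mX_{\lambda'}$. Thus the pair is K-polystable.

\emph{Stability.} In the polystable case $G_D$ is reductive by Lemma \ref{orbit}. Each of the two notions of stability therefore amounts to polystability together with the triviality of $G_D$.

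\emph{Coercivity.} Let $D$ be GIT-polystable. By Lemma \ref{orbit} and \eqref{eq:cocycle}, the functional $\mM+F_D$ is $G_D$-invariant. Write $\omega'=g^*\omega''$ as in Proposition \ref{key}. For $h\in G_D$ we have $h^*\omega'=(gh)^*\omega''$. So \eqref{eq:cocycle}, Lemma \ref{orbit} and \eqref{eq:key} give
\begin{align*}
J_{G_D}(\omega')&\leq C_2\mM^+(\omega')+C_D\,(\kappa_D(g)-\inf\kappa_D+1)\\
&\leq\max\{2C_2,C_D\}\,\big((\mM^++F_D)(\omega')-\inf\kappa_D+1\big).
\end{align*}
This is the required inequality.
\end{proof}

\section{Centered divisors of bounded degree}\label{sec:4}

In this section $(X,L)$ is any polarized manifold, and $T\subset G$ is a maximal torus. We do not assume that $G$ is reductive. We first show that centered divisors detect the reduced norm. The link between this norm and sections of barycentric weight is also used for Fano varieties in \cite{XZ20}.

\begin{lemma}\label{detect}
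Let $\varphi\in\mE^1$ be $T$-invariant with finite entropy, and let $\gamma>0$. Then there is a centered $\bQ$-divisor $D_0\sim_\bQ L$ with
$$F_{D_0}^{\NA}(\varphi)\leq-J_T^{\NA}(\varphi)+\gamma.$$
\end{lemma}

\begin{proof}
By monotone convergence, there is $\psi\geq\varphi$ of the form \eqref{eq:FS} with $\int(\psi-\varphi)\,d\mu_\varphi\leq\gamma$, where the $s_i$ are eigenvectors of normalized weights $\alpha_i$. For every $\xi\in N_\bR$ we have
$$\frac1m\max_i\{\lambda_i+\langle\alpha_i,\xi\rangle\}=\sup\psi_\xi\geq\sup\varphi_\xi\geq J_T^{\NA}(\varphi)+E^{\NA}(\varphi).$$
By linear programming duality, there are rational numbers $p_i\geq0$ with
$$\sum p_i=1,\qquad\sum p_i\alpha_i=0,\qquad\frac1m\sum p_i\lambda_i\geq J_T^{\NA}(\varphi)+E^{\NA}(\varphi).$$
The divisor $D_0:=\frac1m\sum p_i\Div(s_i)$ is centered. Since $m\psi(v)+v(s_i)\geq\lambda_i$ for each $i$, we get
$$\psi(v)+v(D_0)\geq J_T^{\NA}(\varphi)+E^{\NA}(\varphi)\quad\text{for all }v.$$
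Integrate this against $\mu_\varphi$ and use \eqref{eq:FNA}.
\end{proof}

The lemma gives no control on the multiple of $L$ in which $D_0$ is defined. To obtain it, fix a very ample divisor $A$ and an integer $k_0>0$ such that
\begin{enumerate}
\item $k_0L-K_X-nA$ is ample,
\item $H^0(X,k_0L)$ contains an eigenvector $e$ of normalized weight zero.
\end{enumerate}
The barycenter is a rational point of the moment polytope, so some product of eigenvectors has normalized weight zero. Thus every sufficiently divisible $k_0$ will do.

\begin{proposition}\label{approx}
For every integer $k>0$ there is an integer $l(k)>0$ with the following property. For any centered $\bQ$-divisor $D_0\sim_\bQ L$, there is a centered $\bQ$-divisor $D$ such that $l(k)D\in|l(k)L|$ and
$$(k+k_0)\,v(D)\geq k\,v(D_0)-A_X(v)$$
for all valuations $v$ with $A_X(v)<\infty$.
\end{proposition}

\begin{proof}
Write $D_0=\frac1m\Div(s_0)$, where $s_0\in H^0(X,mL)$ has normalized weight zero. The multiplier ideal $\mJ:=\mJ(X,kD_0)$ is $T$-invariant. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{Laz04}, the sheaf $\mJ\otimes L^{k+k_0}$ is generated by
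$$U:=H^0(X,\mJ\otimes L^{k+k_0}).$$
By the valuative description of multiplier ideals (see \cite{JM12}), every $s\in U$ satisfies
\begin{equation}\label{eq:mult}
v(s)\geq k\,v(D_0)-A_X(v).
\end{equation}

We claim that $0$ lies in the convex hull of the normalized weights of $U$. By the subadditivity theorem \cite{DEL00},
$$\mO_X(-k\,\Div(s_0))=\mJ(X,mkD_0)\subset\mJ^m.$$
So $\sigma:=s_0^ke^m$ is a nonzero section of $\mJ^m\otimes L^{m(k+k_0)}$, and it has normalized weight zero. Let $\pi\colon Y\to X$ be a log resolution with $\mJ\cdot\mO_Y=\mO_Y(-Z)$, and put $P:=(k+k_0)\pi^*L-Z$. The space $U$ generates $P$. Hence the ring $\bigoplus_qH^0(Y,qP)$ is finite over its subalgebra $\bigoplus_qU^q$ generated by $U$. Since $\sigma\in H^0(Y,mP)$, we obtain an equation
$$\sigma^d+a_1\sigma^{d-1}+\dots+a_d=0,\qquad a_i\in U^{mi},$$
in the section ring of $L$. If the claim were false, some $\xi\in N_\bR$ would be positive on all normalized weights of $U$. It would then be positive on all normalized weights occurring in the $a_i$. The component of weight zero of the equation would read $\sigma^d=0$, a contradiction. This proves the claim.

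The normalized weights of $H^0(X,(k+k_0)L)$ form a finite set of rational vectors, independent of $D_0$. For each subset whose convex hull contains $0$, choose one way of writing $0$ as a rational convex combination of its elements. Let $p$ be a common denominator of all the chosen coefficients, and put $l(k):=p(k+k_0)$. By the claim, there are eigenvectors $s_1,\dots,s_p\in U$, not necessarily distinct, whose normalized weights add up to zero. Then
$$D:=\frac1{l(k)}\Div(s_1\cdots s_p)$$
is centered. Averaging \eqref{eq:mult} over $s_1,\dots,s_p$ gives the inequality.
\end{proof}

We now define the integer in Theorem \ref{main}. With $C_X$ as in \eqref{eq:nabounds}, we fix
\begin{equation}\label{eq:l}
k>4(nk_0+C_X)\qquad\text{and}\qquad l:=l(k).
\end{equation}

\begin{theorem}\label{thm:unstable}
Suppose that $c_1(L)$ contains no cscK metric. Then there is a centered $B\in|lL|$ such that $(X,\epsilon B;L)$ is K-unstable for every rational $\epsilon>0$.
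\end{theorem}

\begin{proof}
Suppose first that the Futaki character does not vanish on $T$. Choose a one-parameter subgroup $\lambda$ of $T$ with $\Fut_0(\mX_\lambda)<0$. Let $B\in|lL|$ be any centered divisor; one exists by Proposition \ref{approx}. By \eqref{eq:weight} with $H=T$ and Example \ref{ex:centered}, we have $\Fut_{\epsilon B}(\mX_\lambda)=\Fut_0(\mX_\lambda)<0$ for all $\epsilon$.

Now suppose that the Futaki character vanishes on $T$. Take $\varphi$ as in Theorem \ref{BJ}, and put $r:=J_T^{\NA}(\varphi)>0$. Twisting changes neither $r$ nor $M^{\NA}(\varphi)$, so we may assume that $J^{\NA}(\varphi)\leq2r$. As $M^{\NA}(\varphi)\leq0$, the bounds \eqref{eq:nabounds} give
$$\Ent^{\NA}(\varphi)\leq2C_Xr,\qquad Q(\varphi)\leq2nr.$$
By Lemma \ref{detect}, there is a centered $D_0\sim_\bQ L$ with $F_{D_0}^{\NA}(\varphi)\leq-r/2$. Let $D$ be the divisor given by Proposition \ref{approx}. Since the entropy is finite, $\mu_\varphi$ is carried by the valuations with $A_X(v)<\infty$. Integrating the inequality of Proposition \ref{approx}, we find
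\begin{align*}
(k+k_0)F_D^{\NA}(\varphi)&\leq kF_{D_0}^{\NA}(\varphi)+k_0Q(\varphi)+\Ent^{\NA}(\varphi)\\
&\leq\Big(-\frac k2+2nk_0+2C_X\Big)r<0.
\end{align*}
Hence $M^{\NA}(\varphi)+\epsilon F_D^{\NA}(\varphi)<0$ for every $\epsilon>0$.

It remains to pass to test configurations. Let $\varphi_j\to\varphi$ be as in Theorem \ref{Tr}. Then $M^{\NA}(\varphi_j)\to M^{\NA}(\varphi)$, $Q(\varphi_j)\to Q(\varphi)$, and $\mu_{\varphi_j}\to\mu_\varphi$ weakly. The function $v\mapsto v(D)$ is continuous with values in $[0,\infty]$, so
$$\liminf_j\int v(D)\,d\mu_{\varphi_j}\geq\int v(D)\,d\mu_\varphi.$$
By \eqref{eq:FNA} and \eqref{eq:logM}, for every rational $\epsilon>0$ we obtain
$$\limsup_jM_{\epsilon D}^{\NA}(\varphi_j)\leq M^{\NA}(\varphi)+\epsilon F_D^{\NA}(\varphi)<0.$$
Therefore $(X,\epsilon D;L)$ is K-unstable, and we may take $B=lD$.
\end{proof}

\section{Proof of the main result}\label{sec:5}

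We can now combine the last two sections.

\begin{theorem}{\rm (= Theorem \ref{main})}
Let $(X,L)$ be a polarized manifold, and define $l$ by \eqref{eq:l}. Then the statements (1)--(4) of Theorem \ref{main} are equivalent.
\end{theorem}

\begin{proof}
If (1) holds, then $(X,0;L)$ is coercive by Example \ref{ex:coercive}, and (2) follows from Theorem \ref{thm:small}. GIT-polystability is unchanged when a divisor is rescaled, so (2) implies (3). When $G$ is reductive, centered divisors are GIT-polystable by Example \ref{ex:centered}, so (3) implies (4). Finally, Theorem \ref{thm:unstable} shows that (4) fails if (1) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
Statements (2) and (3) are equivalent by Theorem \ref{thm:small}. A polarized pair which admits a cscK cone metric is K-polystable by \cite{AHZ21}, so (1) implies (2).

Assume (3). Since $D$ is ample, the identity component of the group of automorphisms of $X$ preserving $D$ is linear, and hence equals $G_D$. By Theorem \ref{thm:small}, the log K-energy $\mM+(1-\beta)F_D$ is $G_D$-invariant and bounded below by $\delta J_{G_D}-C$ for some $\delta,C>0$. On potentials normalized by $E(u)=0$, the $d_1$-distance to $0$ is bounded above by an affine function of $J$. So the log K-energy is proper for the $d_1$-distance modulo $G_D$. By the log properness theorem of Zheng \cite{Zhe22}, this properness implies the existence of a cscK cone metric of angle $2\pi\beta$ along $D$. Thus (3) implies (1).
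\end{proof}

\begin{remark}
Two cases of Theorem \ref{main} are especially explicit. If $T$ is trivial, then $p=1$ in Proposition \ref{approx}, so one may take any $l>(4n+1)k_0+4C_X$. If $X$ is toric, there is only one centered divisor $D\sim_\bQ L$. Its coefficients are the lattice distances from the barycenter of the polytope to the facets. The theorem then says that $c_1(L)$ contains a cscK metric if and only if $(X,\epsilon D;L)$ is K-semistable for this one divisor and some rational $\epsilon>0$.
\end{remark}

\end{document}
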